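\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\real}{\mathbb{R}}
\newcommand{\ideal}{\partial_\infty}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]

\begin{document}
\title{Scattering data versus lens data in negative curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the scattering data of a compact domain determine its topology and its metric, within a class of pinched negatively curved manifolds of dimension at least three. The boundary need not be convex and trapped geodesics are allowed. In dimensions three and four, strict quarter pinching is enough. When the complement of the domain shrinks to a point, the lens data still determine the manifold, while the scattering data do not even determine its topology.
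\end{abstract}

\maketitle

\section{Introduction}
\subsection{Scattering data and lens data}
Let $M$ be a compact Riemannian manifold with boundary. All metrics and boundaries are smooth, and geodesics have unit speed. Given a unit vector $v$ at $\partial M$ pointing strictly inwards, follow its geodesic up to the first time $\tau_M(v)\in(0,\infty]$ at which it meets $\partial M$ again. If this time is finite, let $S_M(v)$ be the velocity at that moment.

Suppose that $\partial N$ is identified with $\partial M$ by an isometry. Matching the inward normals identifies the tangent spaces of $M$ and $N$ along the boundary.

\begin{defn}
$M$ and $N$ have the same \emph{scattering data} if $S_M$ and $S_N$ have the same domain and agree on it. They have the same \emph{lens data} if in addition $\tau_M=\tau_N$.
\end{defn}

Croke and Wen \cite{CW} proved that the scattering data determine the lens data for surfaces with a generic boundary, no conjugate points and no trapped geodesics. They also showed that this can fail when geodesics are trapped. The problem behind their work is whether the data determine the manifold. We study it in higher dimensions, with no condition on the shape of the boundary or on the trapped geodesics.

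\begin{defn}
A complete connected Riemannian manifold without boundary is \emph{$b$-pinched} if its sectional curvature lies in $[-b^2,-1]$ and the covariant derivative of its curvature tensor is bounded. Put
\[
b_3=b_4=2,\qquad b_n=1+n^{-3/4}\quad(n\ge5).
\]
\end{defn}

Let $M\neq\Sigma$ be a compact domain in a manifold $\Sigma$, and put $U=\Sigma\setminus M$. We say that $\Sigma'$ is obtained by \emph{replacing $M$ with $N$} if gluing $N$ to $\overline U$ along $\partial M=\partial N$ gives a smooth Riemannian manifold $\Sigma'$.

\begin{thm}\label{thm:main}
Let $n\ge3$ and $1\le b<2$. Let $\Sigma$ and $\Sigma'$ be $b$-pinched $n$-manifolds, where $\Sigma'$ is obtained by replacing $M\subset\Sigma$ with $N$. Assume that $M$ and $N$ have the same scattering data.
\begin{enumerate}
\item $M$ and $N$ have the same lens data.
\item If $b\le b_n$, then the identity of $U$ extends to an isometry $\Sigma\to\Sigma'$. In particular $M$ and $N$ are isometric by a map fixing the boundary.
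\end{enumerate}
\end{thm}

The metrics need not be close or analytic, and no relation between the topologies of $M$ and $N$ is assumed. For example, $M$ can be a neighborhood of the convex core of a convex cocompact manifold. It can also be a closed manifold with an arbitrarily small ball removed. For $n\ge4$ the class contains closed manifolds with no hyperbolic metric \cite{GT}. If both boundaries are strictly convex, smoothness of the gluing is automatic: short geodesics have equal lengths by the first variation formula, and these lengths determine the boundary jet \cite{LSU}.

Now shrink the ball to a point $p$. What is left of the data is carried by the geodesic loops $\sigma:[0,\ell]\to\Sigma$ with $\sigma(0)=\sigma(\ell)=p$ and $\ell>0$. The \emph{scattering data at $p$} are the set of pairs $(\dot\sigma(0),\dot\sigma(\ell))$. The \emph{lens data at $p$} are the set of triples $(\dot\sigma(0),\dot\sigma(\ell),\ell)$. Homotopy classes are not recorded. To compare two pointed manifolds we fix a linear isometry $T_p\Sigma\to T_{p'}\Sigma'$. In this limit the two kinds of data behave in opposite ways.

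\begin{thm}\label{thm:point}
Let $n\ge3$, $1\le b<2$ and $b\le b_n$. Two closed $b$-pinched $n$-manifolds with the same lens data at one point are isometric.
\end{thm}

\begin{thm}\label{thm:flex}
Let $(\Sigma,p)$ and $(\Sigma',p')$ be any two closed connected negatively curved manifolds of the same dimension $n\ge2$. After arbitrarily $C^\infty$-small conformal changes of the two metrics, with factor $1$ at $p$ and $p'$, they have the same scattering data at these points.
\end{thm}

\subsection{Scattering rigidity and lens rigidity}
The closest earlier results are the following.
\begin{enumerate}
\item Simple surfaces are lens rigid (L.~Pestov--G.~Uhlmann, \cite{PU}) and scattering rigid (H.~Wen, \cite{We}). Lens rigidity holds among non-trapping oriented surfaces without conjugate points, with no convexity assumption (C.~Guillarmou--M.~Mazzucchelli--L.~Tzou, \cite{GMT}).
\item For $n\ge3$, manifolds with a strictly convex foliation are lens rigid (P.~Stefanov--G.~Uhlmann--A.~Vasy, \cite{SUV}). Such a foliation cannot sweep across a closed geodesic or start from a concave boundary.
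\item Almost flat and almost hyperbolic regions are boundary rigid (D.~Burago--S.~Ivanov, \cite{BI1,BI2}). So are thin bands in simple manifolds (T.~Hershko--L.~Soldevilla Estrada--A.~Song, \cite{HSS}).
\end{enumerate}
For negatively curved manifolds with strictly convex boundary and trapped geodesics, one knows:
\begin{enumerate}
\item deformation lens rigidity, and determination of the conformal class of a surface (C.~Guillarmou, \cite{Gu});
\item lens rigidity among nearby metrics (M.~Ceki\'c--C.~Guillarmou--T.~Lefeuvre, \cite{CGL});
\item scattering rigidity among analytic manifolds (Y.~Guedes Bonthonneau--C.~Guillarmou--M.~J\'ez\'equel, \cite{GGJ}).
\end{enumerate}
Theorem \ref{thm:main} is a global statement for smooth metrics. Theorem \ref{thm:point} should be compared with marked length spectrum rigidity, which for $n\ge3$ was proved for locally symmetric spaces in \cite{BCG,Ha} and for nearby metrics in \cite{GL}.

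\begin{rem}
We assume that both manifolds are pinched. Thus Theorem \ref{thm:main} gives rigidity within this class, not among all Riemannian manifolds. It does not settle the conjectures of Michel \cite{Mi} and Croke \cite{Cr} on simple and SGM manifolds.
\end{rem}

\section{Distance functions}
We will recover distances in the universal cover from the data. The passage from distances to the metric uses the following proposition, which is proved in Section \ref{sec:volume}.

\begin{prop}\label{prop:ext}
Let $X$ be a complete simply connected $n$-manifold, $n\ge3$, with curvature in $[-b_n^2,-1]$, and let $Y$ be a connected Riemannian $n$-manifold. Let a group act isometrically on $X$ and $Y$, let $Z\subset Y$ be nonempty and invariant, and let $\varphi:Z\to X$ be equivariant. Assume that for some $c_0\ge0$
\[
d(\varphi(z_1),\varphi(z_2))\le d(z_1,z_2)+c_0\qquad(z_1,z_2\in Z).
\]
Then there is an equivariant Lipschitz map $P:Y\to X$ such that almost everywhere $|\det dP|\le1$, with equality only where $dP$ is a linear isometry. If $c_0=0$, then $P$ extends $\varphi$.
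\end{prop}

In the rest of this section $X$ is the universal cover of a $b$-pinched manifold, with $b<2$. The letters $c,C$ denote positive constants depending only on $X$. For $p\in X$ and $q\in X\cup\ideal X$ different from $p$, let $v(p,q)$ be the unit vector at $p$ pointing to $q$. Write $d_p=d(p,\cdot)$ and let $H_p$ be the Hessian of $d_p$. The Busemann function of $\xi\in\ideal X$, normalized at a base point, is $B_\xi$. Thus $\nabla B_\xi(p)=-v(p,\xi)$.

For $q\in X$ define $J_{p,q}:T_pX\to T_qX$ by $J_{p,q}\zeta=W(d(p,q))$. Here $W$ is the Jacobi field along $[p,q]$ such that $W(0)=0$ and $\dot W(0)$ is the component of $\zeta$ normal to $v(p,q)$. Constancy of the Wronskian gives $J_{p,q}^*=J_{q,p}$.

We use two standard comparison facts. First, the eigenvalues of $H_p$ on $(\nabla d_p)^\perp$ lie between $\coth d_p$ and $b\coth(bd_p)$. Hence a nonzero normal Jacobi field with $W(0)=0$ satisfies
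\begin{equation}\label{eq:rauch}
\coth t\le \frac{d}{dt}\log|W(t)|\le b\coth(bt).
\end{equation}
Second, if $\gamma_1,\gamma_2$ are rays from the same point, then
\begin{equation}\label{eq:cat}
\frac{\sinh\big(\tfrac12 d(\gamma_1(t),\gamma_2(t))\big)}{\sinh t}\quad\text{is nondecreasing in $t$.}
\end{equation}

\begin{lem}\label{lem:hess}
If $d(p,q)\ge\frac12$, the derivatives of $\nabla d_p(q)$ and $H_p(q)$ with respect to $p$ have norm at most $Ce^{-d(p,q)}$.
\end{lem}

\begin{proof}
Put $\ell=d(p,q)$ and $v=v(q,p)=-\nabla d_p(q)$. In a parallel frame along $[q,p]$, let $\mathcal R(t)$ be the matrix of the Jacobi operator. For a unit vector $\eta\perp v$,
\[
\langle H_p(q)\eta,\eta\rangle=\min\int_0^\ell\big(|\dot W|^2-\langle\mathcal RW,W\rangle\big)\,dt,
\]
where the minimum is over normal fields with $W(0)=\eta$ and $W(\ell)=0$. By \eqref{eq:rauch} the minimizer satisfies $|W(t)|\le e^{-t}$ and $|\dot W(\ell)|\le1/\sinh\ell$. Moving $p$ radially leaves $v$ fixed and changes the minimum at the rate $-|\dot W(\ell)|^2$.

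Now move $p$ at unit speed in the sphere about $q$, with parameter $s$. The variation field has norm at most $e^{t-\ell}$, and $|\partial_sv|\le1/\sinh\ell$. Rotate the frame at $q$ with $v$, at the speed $|\partial_s v|$, and transport it along each geodesic. Its covariant $s$-derivative at time $t$ is at most
\[
\frac1{\sinh\ell}+C\int_0^te^{u-\ell}\,du\le Ce^{t-\ell}.
\]
Since the curvature and its derivative are bounded, $|\partial_s\mathcal R(t)|\le Ce^{t-\ell}$. So in the rotating frame the minimum changes at a rate at most $C\int_0^\ell e^{t-\ell}e^{-2t}dt\le Ce^{-\ell}$. The rotation itself contributes at most $C/\sinh\ell$.
\end{proof}

The next lemma is a form of the bunching estimate behind the $C^1$ regularity of horospherical foliations \cite{HP}.

\begin{lem}\label{lem:bunch}
\begin{enumerate}
\item For $p_1,p_2\in X$, the difference $B_\xi(p_2)-B_\xi(p_1)$ is a $C^1$ function of $v(p_1,\xi)$.
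\item There is $\epsilon>0$ with the following property. Let $\gamma_1,\gamma_2$ be distinct rays from $q$, and let $t_0$ be the time at which $d(\gamma_1(t_0),\gamma_2(t_0))=\epsilon$. If $t_0\ge2$ and $\ell\ge1$, then
\[
|\ell-t_0|-C\le\Big|\log\big|J_{q,\gamma_1(\ell)}\dot\gamma_2(0)\big|\Big|\le3|\ell-t_0|+C.
\]
\end{enumerate}
\end{lem}

\begin{proof}
Let $r=d(p_1,p_2)$ and let $\sigma$ be a ray from $p_1$. For $t\ge r+\frac12$ put
\[
L(t)=J_{p_1,\sigma(t)}^*\nabla d_{p_2}(\sigma(t))\in T_{p_1}X.
\]
The field $W(t)=J_{p_1,\sigma(t)}\zeta$ satisfies $\dot W=H_{p_1}W$ and $|W|\le e^{bt}|\zeta|$. Since $\dot\sigma=\nabla d_{p_1}$ and $H_{p_i}\nabla d_{p_i}=0$,
\[
\frac d{dt}\langle W,\nabla d_{p_2}\rangle=\big\langle(H_{p_1}-H_{p_2})W,\ \nabla d_{p_2}-\nabla d_{p_1}\big\rangle.
\]
Integrating Lemma \ref{lem:hess} along $[p_1,p_2]$ gives
\begin{equation}\label{eq:L}
|\dot L(t)|\le Cr^2e^{2r}e^{(b-2)t}.
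\end{equation}

The vector $L(t)$ is the gradient of $d(\sigma(t),p_2)-t$ with respect to $\dot\sigma(0)$. As $t\to\infty$ these functions converge to $B_\xi(p_2)-B_\xi(p_1)$, where $\xi=\sigma(\infty)$. By \eqref{eq:L} their gradients converge uniformly. This proves (1).

For (2), take $\epsilon\le\frac12$, put $p_i=\gamma_i(t_0)$, and let $\sigma$ run from $p_1$ to $q$. Then $|L(t_0)|=|J_{q,p_1}\dot\gamma_2(0)|$. Since $d_q(p_1)=d_q(p_2)$ and $H_q$ is bounded on $[p_1,p_2]$, this segment meets $\sigma$ at an angle $\frac\pi2+O(\epsilon)$. Hence $d(\sigma(1),p_2)=1+O(\epsilon^2)$. For small $\epsilon$, the angle subtended by $p_1$ and $p_2$ at $\sigma(1)$ therefore lies between $c\epsilon$ and $C\epsilon$, and the same holds for $|L(1)|$. By \eqref{eq:L}, $|L(t_0)-L(1)|\le C\epsilon^2$. After fixing a small $\epsilon$ we get $\big|\log|L(t_0)|\big|\le C$. The claim follows from \eqref{eq:rauch}, whose two bounds lie in $[1,3]$ for $t\ge1$.
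\end{proof}

\section{A map between universal covers}
In this section $n\ge3$, $b<2$, and $\Sigma,\Sigma',M,N$ are as in Theorem \ref{thm:main}. Let $X,X'$ be the universal covers, $\Gamma,\Gamma'$ the deck groups, and $\tilde U,\tilde U'$ the preimages of $U$. Our goal is the following.

\begin{prop}\label{prop:mark}
There are an isomorphism $\rho:\Gamma\to\Gamma'$ and a $\rho$-equivariant bijection $\Phi:\tilde U\to\tilde U'$ covering the identity of $U$ such that, for distinct $p,q\in\tilde U$,
\[
d(\Phi p,\Phi q)=d(p,q),\qquad v(\Phi p,\Phi q)=v(p,q).
\]
\end{prop}

Call $p\in\tilde U$ and $p'\in\tilde U'$ \emph{twins} if they lie over the same point of $U$. We identify the tangent spaces at twins. Since $M$ is compact and $U\ne\emptyset$, there is $r_0>0$ such that every point of $X$ is within a bounded distance of a ball of radius $r_0$ contained in $\tilde U$. In particular, every $\xi\in\ideal X$ is a limit of centers of such balls.

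\begin{lem}\label{lem:transfer}
Let $p,q\in\tilde U$ be distinct, with $[p,q]$ transverse to $\partial\tilde U$. For each twin $p'$ of $p$ there is a twin $q'$ of $q$ such that
\[
v(p',q')=v(p,q),\quad v(q',p')=v(q,p),\quad J_{p',q'}=J_{p,q},\quad J_{q',p'}=J_{q,p}.
\]
\end{lem}

\begin{proof}
The projection $\gamma$ of $[p,q]$ crosses $M$ in finitely many arcs with transverse ends. Replace each by the geodesic of $N$ with the same entering vector. This has the same exiting vector, so we obtain a geodesic $\gamma'$ of $\Sigma'$. Lift it from $p'$ and let $q'$ be the end point.

By transversality the construction depends smoothly on the initial vector. A variation $\gamma_s$ of $\gamma$ with fixed initial point thus gives a variation $\gamma'_s$ with the same initial vectors, and $\gamma'_s(t+e(s))=\gamma_s(t)$ for $t$ near $d(p,q)$, where $e$ is smooth. Both variation fields are normal, so they agree at the end point. This gives $J_{p',q'}=J_{p,q}$. Take adjoints for the last identity.
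\end{proof}

For fixed $p\in\tilde U$, the segment $[p,q]$ is transverse to $\partial\tilde U$ for almost every $q$. This is Sard's theorem for the map $v(p,\cdot)$ on $\partial\tilde U$.

\subsection{The map at infinity}
A pair of twins defines a homeomorphism $\psi_{p,p'}:\ideal X\to\ideal X'$ by
\[
v(p',\psi_{p,p'}(\xi))=v(p,\xi).
\]
For $g\in\Gamma$ and $g'\in\Gamma'$ we have
\begin{equation}\label{eq:equiv}
\psi_{gp,g'p'}=g'\circ\psi_{p,p'}\circ g^{-1}.
\end{equation}
A nontrivial deck transformation fixes at most two points at infinity. We also use Sierpi\'nski's theorem \cite{Si}: if $[0,1]$ is a countable union of disjoint closed sets, only one of them is nonempty.

\begin{lem}\label{lem:psi}
Let $p_1,p_1'$ be twins. Every $p_2\in\tilde U$ has exactly one twin $p_2'$ with $\psi_{p_2,p_2'}=\psi_{p_1,p_1'}$.
\end{lem}

\begin{proof}
For each twin $s$ of $p_2$ consider the closed set
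\[
F_s=\{\xi\in\ideal X:\psi_{p_2,s}(\xi)=\psi_{p_1,p_1'}(\xi)\}.
\]
By \eqref{eq:equiv}, two of these sets share at most two points. This gives uniqueness. For existence we may assume $p_1\ne p_2$. We claim that each $\xi$ other than the two ends of the line through $p_1$ and $p_2$ lies in some $F_s$.

Choose a sequence of points $q\in\tilde U$ converging to $\xi$, with $[p_1,q]$ and $[p_2,q]$ transverse to $\partial\tilde U$. We suppress the index. Apply Lemma \ref{lem:transfer} to $[p_1,q]$, starting from $p_1'$, to get a twin $q'$. Apply it to $[q,p_2]$, starting from $q'$, to get a twin $s$ of $p_2$, which depends on $q$. We show that $s$ stays bounded.

Let $\gamma_i$ be the ray from $q$ through $p_i$, let $\ell_i=d(q,p_i)$, and let $t_0$ be the time in Lemma \ref{lem:bunch}(2). The distance $d(\gamma_1(\ell_i),\gamma_2(\ell_i))$ is at most $2d(p_1,p_2)$. It is at least the distance from $p_i$ to the other ray, which has a positive limit by the choice of $\xi$. By \eqref{eq:cat}, $\ell_i-t_0$ is bounded. Lemma \ref{lem:bunch}(2) now shows that
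\begin{equation}\label{eq:two}
\log|J_{q,p_1}v(q,p_2)|\quad\text{and}\quad\log|J_{q,p_2}v(q,p_1)|
\end{equation}
are bounded.

Define $\ell_1',\ell_2',t_0'$ in the same way from $q',p_1',s$. The Jacobi maps agree with those in $X$, so \eqref{eq:rauch} gives $\ell_i'\to\infty$. The angle at $q'$ equals the angle at $q$, which tends to $0$, so $t_0'\to\infty$. The numbers \eqref{eq:two} are also unchanged. By Lemma \ref{lem:bunch}(2) in $X'$, both $\ell_i'-t_0'$ are bounded. Hence $d(p_1',s)$ is bounded.

The twins of $p_2$ form an orbit of $\Gamma'$, so $s$ is constant along a subsequence. Since $v(p_1',q')=v(p_1,q)$, the points $q'$ converge to $\psi_{p_1,p_1'}(\xi)$. Since $v(s,q')=v(p_2,q)$, they also converge to $\psi_{p_2,s}(\xi)$. This proves the claim.

Remove from $\ideal X$ the two ends of the line and all points lying in two different sets $F_s$. We have removed a countable set from a sphere of dimension at least two, so the rest is dense and path connected. By Sierpi\'nski's theorem it lies in a single $F_s$. That set is closed, so it is all of $\ideal X$.
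\end{proof}

Fix twins $p_0,p_0'$ and put $\psi=\psi_{p_0,p_0'}$. Define $\Phi(p)$ to be the twin of $p$ with $\psi_{p,\Phi(p)}=\psi$. Exchanging the two manifolds shows that $\Phi$ is a bijection.

Define $\rho(g)\in\Gamma'$ by $\Phi(gp_0)=\rho(g)p_0'$. By \eqref{eq:equiv}, $\rho(g)$ acts at infinity as $\psi g\psi^{-1}$. Hence $\rho$ is an isomorphism, and \eqref{eq:equiv} shows that $\Phi$ is equivariant.

Finally, $\Phi$ is a local isometry. Indeed, let $D\subset\tilde U$ be a small ball, and let $\iota_j:D\to\tilde U'$ be the lifts of its projection to $U$. The sets $\{p\in D:\psi_{p,\iota_j(p)}=\psi\}$ are closed in $D$, disjoint, and cover $D$. By Sierpi\'nski's theorem $\Phi|_D$ is one of the $\iota_j$.

\subsection{Lengths}
\begin{proof}[Proof of Proposition \ref{prop:mark}]
Write $p'=\Phi(p)$, and let $B'$ denote the Busemann functions of $X'$. For $p,q\in\tilde U$ put
\[
e_{p,q}(\xi)=\big(B'_{\psi(\xi)}(p')-B'_{\psi(\xi)}(q')\big)-\big(B_\xi(p)-B_\xi(q)\big).
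\]
The functions $B'_{\psi(\xi)}\circ\Phi$ and $B_\xi$ have the same gradient on $\tilde U$. So $e_{p,q}(\xi)$ is locally constant in $p$ and $q$. By Lemma \ref{lem:bunch}(1) it is a $C^1$ function of $v(p,\xi)$.

Suppose $p\ne q$, and let $\xi_\pm$ be the ends of the line through $p$ and $q$, with $\xi_+$ beyond $q$. The vectors $v(p',\psi(\xi_\pm))$ are opposite, and so are the vectors $v(q',\psi(\xi_\pm))$. Hence $p'$ and $q'$ lie on the line from $\psi(\xi_-)$ to $\psi(\xi_+)$. Let $d^*$ be the signed distance from $p'$ to $q'$ along it. Then
\begin{equation}\label{eq:odd}
e_{p,q}(\xi_+)=d^*-d(p,q)=-e_{p,q}(\xi_-).
\end{equation}
Moreover, each bracket in the definition of $e_{p,q}$ has an extremum at $\xi_+$. So $\xi_+$ is a critical point of $e_{p,q}$.

Let $D\subset\tilde U$ be an open ball with center $q$, not containing $p$. If the ray from $p$ to $\xi$ meets $D$ at $q_1$, then $e_{p,q}=e_{p,q_1}$ has a critical point at $\xi$. Thus $e_{p,q}$ is locally constant on the open set of such $\xi$.

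Now fix distinct $p_1,p_2\in\tilde U$ and any $\xi_0\in\ideal X$. Take balls of radius $r_0$ in $\tilde U$ with centers $q_k\to\xi_0$. Let $\xi_k$ be the end of the ray from $p_1$ through $q_k$, so that $\xi_k\to\xi_0$. The distance from $q_k$ to the ray $[p_2,\xi_k)$ tends to $0$. Hence, for large $k$, the function
\[
e_{p_1,p_2}=e_{p_1,q_k}-e_{p_2,q_k}
\]
is constant near $\xi_k$. It is $C^1$ and its derivative vanishes on a dense set, so it is constant. By \eqref{eq:odd} the constant is $0$, and $d^*=d(p_1,p_2)$. This gives both identities.
\end{proof}

\section{Proof of the main theorem}
\begin{proof}[Proof of Theorem \ref{thm:main}]
The map $\Phi$ extends to the closures of $\tilde U$ and $\tilde U'$, and the identities of Proposition \ref{prop:mark} persist. Apply them to the end points of a lifted geodesic of $M$ with entering vector $v$ and finite length $\tau_M(v)$. The geodesic of $\Sigma'$ with initial vector $v$ is then on $\partial N$ at time $\tau_M(v)$. So $\tau_N\le\tau_M$, and symmetry gives (1).

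Suppose $b\le b_n$. Apply Proposition \ref{prop:ext} to $\Phi^{-1}$, with $c_0=0$. The resulting map descends to $P:\Sigma'\to\Sigma$, equal to the identity on $U$. If $\Sigma$ is compact, $P$ is a homotopy equivalence of closed manifolds. Otherwise $P$ is proper, and points outside a compact set have exactly one preimage. In both cases $P$ has degree one modulo $2$, so it is onto. Hence $M\subset P(N)$, and
\[
\vol(M)\le\int_N|\det dP|\le\vol(N).
\]
Exchanging the roles gives $P':\Sigma\to\Sigma'$ and the opposite inequality. Therefore $dP$ and $dP'$ are linear isometries almost everywhere, and both maps are $1$-Lipschitz.

The lift $Q:X\to X$ of $P\circ P'$ is $1$-Lipschitz and fixes $\tilde U$ pointwise. For $y\in X$ and $q\in\tilde U$ we have $d(Qy,q)\le d(y,q)$. Letting $q\to\xi$ gives $B_\xi(Qy)\le B_\xi(y)$ for every $\xi$, which forces $Qy=y$. Likewise $P'\circ P$ is the identity. So $P'$ is a distance preserving bijection, and hence a smooth isometry.
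\end{proof}

\section{Loops at a point}
\subsection{Lens data}
\begin{proof}[Proof of Theorem \ref{thm:point}]
Let $(\Sigma,p)$ and $(\Sigma',p')$ be the two manifolds. Each geodesic loop $\sigma$ at $p$ has a partner $\sigma'$ at $p'$ with the same parameter interval and the same velocities at both ends. We build a conjugacy of the geodesic flows from this correspondence. Distances between unit vectors are taken in the Sasaki metric. The time $t$ maps of both flows are $Ce^{b|t|}$-Lipschitz.

Let $v$ be a unit vector of $\Sigma$, and let $\gamma$ be a lift of its geodesic to $X$. Fix $R>\operatorname{diam}\Sigma$. In this proof constants may depend on $R$. For large $T$, a \emph{$T$-approximation} of $v$ is a segment $\sigma=[x,y]$, where $x$ and $y$ are lifts of $p$ within distance $R$ of $\gamma(-T)$ and $\gamma(T)$. Parametrize it so that $\sigma(0)$ is its point nearest to $\gamma(0)$, and regard it also as a loop at $p$. Since the curvature is at most $-1$,
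\begin{equation}\label{eq:shadow}
d(\dot\sigma(0),v)\le Ce^{-T}.
\end{equation}

Suppose that two $T$-approximations $\sigma_1,\sigma_2$ have the same initial point. Their lengths are $2T+O(1)$ and their final points are within $2R$ of each other. So their initial velocities differ by at most $Ce^{-2T}$. Their initial times are $-T+O(1)$, and differ by at most $Ce^{-T}$ by \eqref{eq:shadow}. Flowing forward in $\Sigma'$ gives
\[
d(\dot\sigma_1'(0),\dot\sigma_2'(0))\le Ce^{(b-2)T}.
\]
If instead the final points agree, we get the same bound by flowing backward from the final velocities. Changing one end at a time gives the bound for any two $T$-approximations. For $0\le s\le1$, a $(T+s)$-approximation is a $T$-approximation with $R+1$ in place of $R$. Summing a geometric series, we find a unit vector $F(v)$ of $\Sigma'$, independent of $R$, such that
\begin{equation}\label{eq:F}
d(\dot\sigma'(0),F(v))\le Ce^{(b-2)T}
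\end{equation}
for every $T$-approximation $\sigma$ of $v$.

After enlarging $R$, the same segment approximates all vectors close enough to $v$, with a small shift of the parameter. So $F$ is continuous. It also approximates $\dot\gamma(t)$ for fixed $t$, with a shift $t+o(1)$ as $T\to\infty$. So $F$ commutes with the flows. Define $F'$ in the opposite direction. Up to a bounded change of $R$, the loop $\sigma'$ is a $T$-approximation of its own velocity $\dot\sigma'(0)$. Hence $d(F'(\dot\sigma'(0)),\dot\sigma(0))\to0$. By \eqref{eq:shadow}, \eqref{eq:F} and continuity, $F'(F(v))=v$. By symmetry, $F$ is a homeomorphism.

As $n\ge3$, the unit tangent bundles of $X$ and $X'$ are simply connected. So $F$ lifts to a conjugacy between them, equivariant for an isomorphism $\rho:\Gamma\to\Gamma'$. Fix $o\in X$ and $o'\in X'$. The image of the unit sphere at $go$ lies over a ball about $\rho(g)o'$ whose radius does not depend on $g$. Geodesic segments go to geodesic segments of equal length. Therefore
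\[
d(\rho(g_1)o',\rho(g_2)o')-d(g_1o,g_2o)
\]
is bounded.

Proposition \ref{prop:ext}, applied to the orbit maps, gives homotopy equivalences $P:\Sigma'\to\Sigma$ and $P':\Sigma\to\Sigma'$ with Jacobians at most $1$. Both are onto, so the volumes are equal and both maps are $1$-Lipschitz. A surjective $1$-Lipschitz map of a compact metric space to itself is an isometry. Applying this to $P\circ P'$ shows that $P'$ preserves distances.
\end{proof}

\subsection{Scattering data}
In negative curvature each nontrivial element of $\pi_1(\Sigma,p)$ contains exactly one geodesic loop, which depends continuously on the metric. We use this to follow loops under perturbations. The pair $(\dot\sigma(0),\dot\sigma(\ell))$ will be called the \emph{ends} of $\sigma$. A loop is \emph{prime} if it does not pass through $p$ at an interior time. This is an open condition.

The ends of loops are dense among pairs of unit vectors, even after finitely many loops are discarded. Indeed, for any $\xi,\eta\in\ideal X$ there are $g_k\in\Gamma$ with $g_ko\to\xi$ and $g_k^{-1}o\to\eta$. This is the duality property of cocompact groups in negative curvature \cite{Eb}.

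\begin{lem}\label{lem:move}
Let $\sigma$ be a prime loop, and let $\mathcal F$ be a finite set of prime loops containing neither $\sigma$ nor its reverse. Every pair of unit vectors close enough to the ends of $\sigma$ becomes the ends of $\sigma$ after a conformal change supported away from $p$ and $\mathcal F$. The change tends to zero in $C^\infty$ as the pair tends to the original ends.
\end{lem}

\begin{proof}
Two prime loops that overlap along an arc coincide up to reversal. So $\sigma$ meets itself and the loops of $\mathcal F$ in finitely many points. Choose a small ball that avoids $p$ and $\mathcal F$ and meets $\sigma$ in a single arc, traversed once.

Follow the geodesic with the new initial vector forward into this ball, and the geodesic with the new final vector backward into it. Join them there with a cutoff. The curvature vector $k$ of the resulting curve is $C^\infty$-small and supported well inside the ball. In a tubular neighborhood, let $u$ be the inner product of $k$ with the normal coordinate, multiplied by a fixed cutoff. Then $u=0$ and $\nabla u=k$ along the curve. So the curve is a geodesic once the metric is multiplied by $e^{2u}$.
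\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:flex}]
We use Cantor's back-and-forth method. At each stage each manifold has a finite set of \emph{frozen} prime loops, closed under reversal. The two sets have the same ends, and no two frozen loops have opposite initial vectors. Thus one frozen loop is never the geodesic continuation of another. All later perturbations will be supported away from the base points and the frozen loops. Initially nothing is frozen.

An unfrozen loop $\sigma$ can be made prime by an arbitrarily small perturbation. To see this, split it into prime loops $\sigma_1,\dots,\sigma_m$ and suppose $m\ge2$. The loops $\sigma_1$ and $\sigma_2$ are not reverses of each other, and they are not both frozen. Apply Lemma \ref{lem:move} to one that is not frozen, keeping the other fixed if it is a different loop. We can arrange that the final vector of $\sigma_1$ differs from the initial vector of $\sigma_2$. If the perturbation is small, a lift of $\sigma$ meets no new lift of $p$, and it can no longer meet all the old ones. So $m$ decreases, and we repeat.

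Enumerate the nontrivial elements of both fundamental groups. At an odd stage, take the first unfrozen loop $\sigma$ of $\Sigma$ and make it prime. Lemma \ref{lem:move} provides an open set $\mathcal O$ of pairs to which its ends can be moved by a perturbation as small as we prescribe. Choose an unfrozen loop $\sigma'$ of $\Sigma'$ with ends in $\mathcal O$, and make it prime while keeping its ends in $\mathcal O$. Move these ends slightly to a pair $(v,w)\in\mathcal O$ such that $v\ne w$ and neither $-v$ nor $w$ is the initial vector of a frozen loop. Move the ends of $\sigma$ to $(v,w)$ as well. Freeze $\sigma$, $\sigma'$ and their reverses. At an even stage, exchange the roles of the manifolds.

Take the perturbations so small that the metrics converge in $C^\infty$ to negatively curved metrics in prescribed neighborhoods of the original ones. Frozen loops remain geodesics with the same ends, and every nontrivial class is frozen at some stage. So the limit metrics have the same scattering data at $p$ and $p'$.
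\end{proof}

\section{Maps that do not increase volume}\label{sec:volume}
It remains to prove Proposition \ref{prop:ext}. Following Burago and Ivanov \cite{BI1,BI2}, we extend Busemann functions one at a time and then project back to $X$. As in their work and in the barycenter method of \cite{BCG}, the projection is the zero of a vector field. Here the vector field is the Steiner point \cite{Sc} of a convex body in the tangent space.

Integrals $\int\cdot\,dv$ are taken over the unit sphere with its probability measure. Put $\kappa_n=\int|v_1|\,dv$. If $G$ is a standard Gaussian vector in $\real^n$, then $\kappa_n=\sqrt{2/\pi}\,/\,\mathbb E|G|$. So
\[
\kappa_3=\frac12,\qquad\kappa_4=\frac4{3\pi},\qquad\kappa_n\ge\sqrt{\frac2{\pi n}}.
\]
Set $\delta=b_n-1$ and
\[
\theta=\max\Big\{\frac2{n^2},\ \frac{(\delta-1/n)^2}{\delta+1/2}\Big\},\qquad \mu=\frac{n\theta}{4\kappa_n}.
\]
Then $\mu<1$. Indeed, $\mu=4/9$ for $n=3$ and $\mu=9\pi/32$ for $n=4$. For $n\ge5$ we have $\theta\le2n^{-3/2}$, so $\mu\le\sqrt{\pi/8}$.

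\begin{lem}\label{lem:convex}
If $h$ is the support function of a convex body in $\real^n$ containing $0$, then $\kappa_n\int|\nabla h|\,dv\le\int h\,dv$, where $\nabla h$ is the gradient in $\real^n$.
\end{lem}

\begin{proof}
First let $k(t)\ge0$, $t\in\real/2\pi\mathbb Z$, be a planar support function. We claim that $\int|k'|\le\int k$. By mollifying we may assume that $k$ is smooth. The boundary point $\beta=(k+ik')e^{it}$ has speed $k+k''\ge0$, and $|\beta|=k$ wherever $k'=0$. On a component $(t_1,t_2)$ of $\{k'\ne0\}$ we therefore have
\[
\int_{t_1}^{t_2}|k'|=\big||\beta(t_2)|-|\beta(t_1)|\big|\le\int_{t_1}^{t_2}(k+k'')=\int_{t_1}^{t_2}k.
\]
Summing proves the claim.

Now use the Gaussian rotation of Maurey and Pisier \cite{Pi}. For independent standard Gaussian vectors $G,G'$, apply the claim to $k(t)=h(G\cos t+G'\sin t)$ and take expectations. By rotation invariance, $\mathbb E|\langle\nabla h(G),G'\rangle|\le\mathbb E\,h(G)$. The left side is $\sqrt{2/\pi}\int|\nabla h|\,dv$ and the right side is $\mathbb E|G|\int h\,dv$.
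\end{proof}

\begin{lem}\label{lem:matrix}
Let $h$ be a support function that is positive on the unit sphere, and put $\bar h=\int h\,dv$. Write $\nabla h(v)=r\nu$ with $r>0$ and $|\nu|=1$. Let $E=E(v)$ be a measurable family of symmetric matrices with $E\nu=0$ and $0\le E\le\delta$. Define
\[
A\eta=n\int r\,\langle v+Ev,\eta\rangle\,v\,dv.
\]
Then every symmetric $\Lambda\ge0$ satisfies
\begin{equation}\label{eq:key}
\tr(A\Lambda)\ge\bar h\,\big((1-\mu)\tr\Lambda+\mu\,n(\det\Lambda)^{1/n}\big).
\end{equation}
\end{lem}

\begin{proof}
We may assume $\Lambda>0$. Write $\Lambda v=av+w$ with $w\perp v$, and put $\bar a=\tr\Lambda/n$. On the sphere, $a$ has gradient $2w$ and Laplacian $-2n(a-\bar a)$. Integration by parts gives
\[
\int ha\,dv=\bar h\bar a+\frac1n\int r\langle\nu,w\rangle\,dv.
\]
Write $v=c\nu+s\tau$, where $\tau\perp\nu$ is a unit vector. Then $h=rc$, so $0<c\le1$. Put $e=\langle E\tau,\tau\rangle\in[0,\delta]$. We obtain
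\begin{equation}\label{eq:split}
\frac1n\tr(A\Lambda)-\bar h\bar a=\int r\,\big(ma+\langle\zeta,w\rangle\big)\,dv,
\end{equation}
where $\zeta$ is the component of $Ev+\nu/n$ normal to $v$, and
\[
m=1-c+es^2=s^2(t+e),\qquad t=\frac1{1+c}\ge\frac12.
\]
Since $|Ev|^2\le\delta es^2$ and $Ev\perp\nu$,
\[
|\zeta|^2\le s^2\Big(\delta e+\frac1{n^2}-e^2s^2-\frac{2ce}n\Big)\le s^2\Big(\Big(\delta-\frac2n\Big)e+\frac{2t}{n^2}\Big).
\]
The second step uses $\frac2n(1-c)e-e^2s^2\le\frac{1-c}{n^2(1+c)}$. When $s\neq0$, the ratio of the last bound to $m$ is a monotone function of $e/t\in[0,2\delta]$. Its values at the end points are the two numbers in the definition of $\theta$. Hence $|\zeta|^2\le\theta m$, and
\begin{equation}\label{eq:square}
ma+\langle\zeta,w\rangle\ge-\frac{\theta|w|^2}{4a}.
\end{equation}

Let $\lambda_-$ and $\lambda_+$ be the extreme eigenvalues of $\Lambda$. From $(\lambda_+-\Lambda)(\Lambda-\lambda_-)\ge0$ we get, as in \cite{SM},
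\[
\frac{|w|^2}a\le\lambda_++\lambda_--a-\frac{\lambda_+\lambda_-}a\le\big(\sqrt{\lambda_+}-\sqrt{\lambda_-}\big)^2\le\tr\Lambda-n(\det\Lambda)^{1/n}.
\]
For the last step, replace both $\lambda_\pm$ by their geometric mean and apply the arithmetic-geometric mean inequality. Insert this and \eqref{eq:square} in \eqref{eq:split}, and use $\int r\,dv\le\bar h/\kappa_n$ from Lemma \ref{lem:convex}. The result is \eqref{eq:key}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:ext}]
Busemann functions on $X$ are $C^2$, and their Hessians depend continuously on the point and on $\xi$. The Hessian of $B_\xi$ annihilates $\nabla B_\xi$, and its other eigenvalues lie in $[1,1+\delta]$; see \cite{HI}.

For $x\in Y$, let $\xi\mapsto f_\xi(x)$ be the lower semicontinuous envelope of
\[
\xi\mapsto\inf_{z\in Z}\big(B_\xi(\varphi(z))+d(z,x)\big).
\]
Each $f_\xi$ is $1$-Lipschitz, and the hypothesis on $\varphi$ gives
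\begin{equation}\label{eq:f}
|f_\xi(x)-B_\xi(\varphi(z))|\le d(z,x)+c_0\qquad(z\in Z).
\end{equation}
For $y\in X$ and $v\in T_yX$ define
\[
h(x,y,v)=\max_{\xi\in\ideal X}e^{B_\xi(y)-f_\xi(x)}\langle\nabla B_\xi(y),v\rangle,\qquad V(x,y)=n\int h(x,y,v)\,v\,dv.
\]
For $v\ne0$ the maximum is positive, and it is attained by semicontinuity. These definitions do not depend on the normalization of the Busemann functions, so they are equivariant. By \eqref{eq:f}, the mean $\bar h(x,y)$ has a positive lower bound that is uniform in $y$ and locally uniform in $x$. Also
\begin{equation}\label{eq:lip}
h(x_1,y,v)\le e^{d(x,x_1)}h(x,y,v).
\end{equation}

As a function of $v$, $h$ is a support function, so it is differentiable at almost every $v$. At such a $v$ the maximizing $\xi$ is unique, and $\nabla h=r\nu$ with $r=e^{B_\xi(y)-f_\xi(x)}$ and $\nu=\nabla B_\xi(y)$. Maximizers for nearby $(x,y,v)$, and their values of $r$, converge to these. The covariant derivative in $y$ of $e^{B_\xi-f_\xi(x)}\nabla B_\xi$ is $r(I+E)$, where
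\[
E=\nu\otimes\nu+\operatorname{Hess}B_\xi-I,\qquad E\nu=0,\qquad0\le E\le\delta.
\]
So if $y$ moves with velocity $\eta$ and $v$ is parallel, the derivative of $h$ is $r\langle v+Ev,\eta\rangle$. By dominated convergence, $V$ is differentiable in $y$. Its covariant derivative is the operator $A$ of Lemma \ref{lem:matrix}, and $A$ is continuous in $(x,y)$.

Taking $\Lambda=\eta\otimes\eta$ in \eqref{eq:key} gives $\langle A\eta,\eta\rangle\ge(1-\mu)\bar h|\eta|^2$. Hence along any geodesic $\gamma$ the function $\langle V(x,\gamma),\dot\gamma\rangle$ increases at a rate bounded below. It follows that $V(x,\cdot)$ points outwards on large spheres and has exactly one zero. Call this zero $P(x)$.

The map $P$ is equivariant. It is locally Lipschitz, by \eqref{eq:lip} and the same lower bound on $A$. If $c_0=0$ and $z\in Z$, then \eqref{eq:f} gives $h(z,\varphi(z),v)=|v|$, so $P(z)=\varphi(z)$.

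Let $P$ be differentiable at $x$, and put $y=P(x)$ and $D=dP(x)$. Since $V(\cdot,P(\cdot))=0$ and $A$ is continuous, the map $V(\cdot,y)$ is differentiable at $x$ with derivative $-AD$. Denote the sum of the singular values of a linear map by $\|\cdot\|_1$. Keep $y$ fixed. For almost every $x_1$, Fubini's theorem and \eqref{eq:lip} give
\[
\|d_xV(x_1,y)\|_1=\Big\|n\int v\otimes d_xh\,dv\Big\|_1\le n\,\bar h(x_1,y).
\]
The derivative of a Lipschitz map at a point of differentiability is the limit of the averages of its derivative over small balls. Therefore $\|AD\|_1\le n\,\bar h(x,y)$.

Write $D=\Lambda O$, where $O:T_xY\to T_yX$ is a linear isometry and $\Lambda\ge0$ is symmetric. Then $\tr(A\Lambda)\le\|AD\|_1\le n\bar h$, and \eqref{eq:key} yields
\[
(1-\mu)\frac{\tr\Lambda}n+\mu(\det\Lambda)^{1/n}\le1.
\]
Since $\mu<1$, this bounds $\|D\|$ uniformly, so $P$ is Lipschitz. By the arithmetic-geometric mean inequality it also gives $\det\Lambda\le1$, with equality only if $\Lambda=I$.
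\end{proof}

\end{document}
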